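\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{algorithm}{Stabilized Renormalization Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\hl}{{\triangleleft}}
\newcommand{\hr}{{\triangleright}}

\begin{document}

\title[Stabilized Chebyshev based renormalization]{Stabilized Chebyshev based renormalization with optimal exponents for quantum ground state energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

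\begin{abstract}
The ground state energy per site of a local Hamiltonian on $\mathbb{Z}^D$ can be computed to accuracy $\eps$ by cutting the lattice into cubes. For classical spins this costs $\exp(O(\eps^{-(D-1)}))$ operations per site, whereas for quantum spins it costs $\exp(O(\eps^{-D}))$. We determine the optimal exponent of $1/\eps$ for quantum spins in every dimension. As in the stabilized local time-stepping method of Grote, Michel and Sauter \cite{GMS}, we combine damped Chebyshev polynomials with a time-step that is independent of the stiff part of the operator. The resulting randomized classical algorithm needs $\exp(O(k))$ operations per site, where $k=\eps^{-1/2}$ for $D=1$, $k=\eps^{-1}\log(1/\eps)$ for $D=2$, and $k=\eps^{-(D-1)}$ for $D\geq3$. Neither a spectral gap nor an area law is assumed. Under the gap exponential time hypothesis, $k$ is optimal up to a constant factor for $D\geq 3$ and up to logarithmic factors for $D=1,2$.
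\end{abstract}

\maketitle

\section{Introduction}

Computing the smallest eigenvalue of a local Hamiltonian is a basic task of many-body physics and the central problem of Hamiltonian complexity. For $n$ spins the matrix has dimension exponential in $n$, and approximating its smallest eigenvalue to inverse polynomial accuracy is QMA-complete even on a line \cite{AGIK}. The quantity of physical interest, however, is usually the energy per site. On the lattice $\mathbb{Z}^D$ it can be computed to accuracy $\eps$ by cutting the system into cubes of side $O(1/\eps)$ and treating each cube separately.

For classical spins, dynamic programming solves a cube at a cost exponential in its cross-section, that is, in $\eps^{-(D-1)}$. For quantum spins, the two sides of a cut may be entangled far beyond the sites next to it, and diagonalization has a cost exponential in the volume $\eps^{-D}$. This discrepancy is already present in the work of Bansal, Bravyi and Terhal \cite{BBT}, who introduced approximation schemes for classical and quantum spins on planar graphs. Brand\~ao and Harrow \cite{BH} and Bergamaschi \cite{Ber} later treated wider classes of graphs. For several classical planar problems, Marx \cite{Marx} showed that a cost exponential in $1/\eps$ is essentially optimal. For general quantum lattice Hamiltonians, to the best of our knowledge, the exponent $D$ has been neither improved nor shown to be necessary in any dimension.

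Faster methods are known under additional assumptions. They follow the renormalization schemes of Wilson \cite{Wil} and White \cite{Wh92}, which replace the state space of a block by a small subspace. For chains with a spectral gap, Arad, Kitaev, Landau and Vazirani \cite{AKLV} used Chebyshev polynomials to bound the size of that subspace, and Landau, Vazirani and Vidick \cite{LVV} gave a polynomial time algorithm. Arad et al.\ \cite{ALVV} extended this approach to chains with few low-lying states. Huang \cite{Hua} improved the dependence on $\eps$ for chains with a gap or an area law. In two dimensions, a gap was recently shown to imply an area law \cite{OAI}. Without a uniform gap, ground states can have extensive entanglement even on a line; see, e.g., \cite{ABHHT}. Kuwahara, Alhambra and Anshu \cite{KAA} represented Gibbs states of arbitrary chains with a bond dimension subexponential in the inverse temperature $\beta$. Their algorithm, however, is exponential in $\beta$, and accuracy $\eps$ calls for $\beta\sim1/\eps$.

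Our starting point comes from the time integration of wave equations. In \cite{GMS}, Grote, Michel and Sauter stabilized a leapfrog based local time-stepping method by using damped Chebyshev polynomials. Thereby they obtained a CFL condition that involves only the mildly stiff part of the operator, however stiff the remainder may be. A lattice Hamiltonian splits in the same way. We surround the core of a block by a collar of $s$ layers. The couplings between the layers form the mild part, of total strength $J$, while the core and the whole exterior belong to the stiff part. We take the damped polynomial of \cite{GMS}, now with strong damping, and apply it to the propagator over the time-step $\Delta t=1/J$. It shows that the logarithm of the dimension of the core can be reduced by any fixed factor, down to the order of the volume of the collar, at an energy cost $O(J/s^2)$. Cutting along a single layer would cost about $J/s$.

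By repeating this truncation on nested cubes, we compute the energy per site with $n\,2^{O(k_D(\eps))}$ operations, where
\begin{equation}\label{kD}
k_1(\eps):=\eps^{-1/2},\qquad k_2(\eps):=\eps^{-1}\log(1/\eps),\qquad k_D(\eps):=\eps^{-(D-1)}\quad(D\geq3).
\end{equation}
We also prove that none of these powers of $1/\eps$ can be lowered unless the randomized exponential time hypothesis fails. Hence quantum and classical spins have the same optimal exponent for $D\geq2$, while for quantum chains it equals $1/2$.

The paper is organized as follows. In Section 2, we fix the notation, describe a single truncation and list the algorithm. In Section 3, we estimate the propagator independently of the stiff part, bound the error of a truncation and prove the main result, Theorem \ref{ThmMain}. Section 4 contains the lower bounds. Two technical lemmas are deferred to the appendices.

Several other ingredients are borrowed. Damped Chebyshev polynomials are classical for parabolic problems and were introduced into leapfrog schemes in \cite{CHS}. The idea of distributing the rank of a Chebyshev filter over many adjacent cuts is due to \cite{AKLV}, and that of alternating random subspaces with filters along a tree is due to \cite{ALVV}. Gap-free eigenvalue bounds from a random start are known for the Lanczos method \cite{KW}. Our truncation resembles the perturbed density matrix of \cite{Wh05}. Unlike \cite{ALVV}, we do not try to preserve the ground state, only its energy.

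\section{Galerkin Renormalization on Nested Cubes}

\subsection{The Local Hamiltonian Problem}

Fix $D\geq1$ and $d\geq2$. In Sections 2 and 3, $C$ denotes constants that depend only on $D$ and $d$. Let $\Omega\subset\mathbb{Z}^D$ be any set of $n$ sites. For $X\subset\mathbb{Z}^D$, let $\HH_X$ be the tensor product of one copy of $\mathbb{C}^d$ for each site of $X\cap\Omega$; the empty product is $\mathbb{C}$. We consider
\begin{equation}\label{Ham}
H=\sum_{x\in\mathbb{Z}^D}h_x,\qquad h_x=h_x^*,\qquad\|h_x\|\leq1,
\end{equation}
where $h_x$ acts on the sites of the \emph{cell} $x+\{0,1\}^D$ and vanishes if the cell does not meet $\Omega$. Thus there are at most $2^Dn$ nonzero terms. Every bounded interaction of finite range takes this form after grouping sites and rescaling.

We denote by $E_0(H)$ the smallest eigenvalue of $H$. For a subspace $V$, we denote by $H|_V$ the Galerkin restriction of $H$, so that $E_0(H|_V)\geq E_0(H)$. Given $0<\eps\leq1/2$, we seek a unit vector $\Psi$ with
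\begin{equation}\label{goal}
\langle\Psi,H\Psi\rangle\leq E_0(H)+\eps n .
\end{equation}
We count arithmetic operations and regard the diagonalization of a Hermitian matrix and the drawing of a random unit vector as having cost polynomial in the dimension. Rounding is addressed in Remark \ref{RemRound}.

\subsection{Truncation of a Layered Hamiltonian}\label{SecLayer}

\begin{definition}
Let $s\geq1$ and let $\HH_0,\dots,\HH_{s+1}$ be finite-dimensional Hilbert spaces. An operator on their tensor product is \emph{layered} if
\begin{equation}\label{layered}
H=\sum_{i=0}^{s+1}H_i-\sum_{j=1}^{s+1}V_j,\qquad V_j=\sum_\mu c_{j\mu}\,L_{j\mu}\otimes R_{j\mu}.
\end{equation}
Here $H_i$ is any Hermitian operator on $\HH_i$, $c_{j\mu}\geq0$, and $L_{j\mu}$ and $R_{j\mu}$ are Hermitian operators of norm at most one on $\HH_{j-1}$ and $\HH_j$, respectively.
\end{definition}

We call $\HH_0$ the core, $\CC:=\HH_1\otimes\dots\otimes\HH_s$ the collar, and $\HH_{s+1}$ the exterior. Only energy differences will matter, so we shift each $H_i$ to have smallest eigenvalue zero. Let $J_j:=\sum_\mu c_{j\mu}$ and let $J>0$, $W$ and $\kappa\geq2$ satisfy
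\begin{equation}\label{params}
\sum_{j}J_j\leq J,\qquad\dim\CC\leq e^W,\qquad\dim\HH_0\leq e^\kappa,\qquad\|H-E_0(H)\|\leq e^\kappa .
\end{equation}
For a stabilization parameter $0<\vartheta\leq1$, we set
\begin{equation}\label{CFL}
\Delta t:=1/J,\qquad p:=\lceil5\kappa/\vartheta\rceil,\qquad\lambda_*:=e^{-5p-9\kappa}.
\end{equation}
The first relation is our CFL condition; it does not involve the $H_i$.

Next, we replace the exterior by a noise term. For operators $Y$ on $\HH_0\otimes\CC$, let
\[
\mathcal{L}Y:=-H_{\rm in}Y-YH_{\rm in}+\sum_\mu c_{s+1,\mu}L_{s+1,\mu}YL_{s+1,\mu},
\qquad H_{\rm in}:=\sum_{i=0}^sH_i-\sum_{j=1}^sV_j .
\]
The map $\mathcal{L}$ is self-adjoint for the Hilbert--Schmidt scalar product. Given a unit vector $g\in\HH_0$, we define operators on $\HH_0$ by
\begin{equation}\label{rho}
\varrho(t):=\tr_{\CC}\,e^{t\mathcal{L}}(gg^*\otimes I_{\CC}),\qquad\varrho:=\sum_{l=0}^p\varrho(l\Delta t).
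\end{equation}
They are positive semi-definite; see (\ref{rhoG}) below.

\begin{definition}\label{DefAdm}
Let $S\subset\HH_0$ be a subspace and $Q$ the orthogonal projection onto $S^\perp$. We call $S$ \emph{admissible} for $g$ if $\|Q\varrho Q\|\leq\lambda_*$ and $\dim S$ is at most the number of eigenvalues of $\varrho$ above $\lambda_*/4$.
\end{definition}

The eigenvectors of $\varrho$ with eigenvalues above $\lambda_*/2$ span an admissible subspace, which is computed without any knowledge of $H_{s+1}$. Since $\varrho\geq gg^*$, admissible subspaces are nonzero.

\subsection{Hierarchical Formulation}\label{SecHier}

Let $m\geq1$ be the number of levels and set
\begin{equation}\label{scales}
\Gamma:=2^{D+8},\quad r_0:=2\Gamma\,2^{m\max\{D-1,1\}},\quad r_i:=2^ir_0,\quad s_i:=2^{-(D-1)i}\,\frac{r_0}{2}
\end{equation}
for $0\leq i\leq m$. The $s_i$ are non-increasing integers with $s_i\geq\Gamma$. We further set
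\begin{equation}\label{kW}
k:=r_0^D,\qquad W:=Dk\log d,\qquad\kappa:=5\cdot2^DW,\qquad\vartheta_i:=\Gamma/s_i .
\end{equation}

Given a shift $z\in\mathbb{Z}^D$, the cubes of level $i$ are the sets $z+r_iy+\{0,\dots,r_i-1\}^D$, $y\in\mathbb{Z}^D$. Each cube $A$ of level $i\geq1$ is the union of $2^D$ children of level $i-1$. The \emph{depth} of a point is its $\ell^\infty$-distance from $\mathbb{Z}^D\setminus A$. The points of depth larger than $s_i$ form the core of $A$. Those of depth $s_i,\dots,1$ form the layers $1,\dots,s_i$ of its collar. We shall use three facts:
\begin{enumerate}
\item[(G1)] Every collar has at most $2Dr_i^{D-1}s_i=Dk$ points, and the cores of level $0$ are empty.
\item[(G2)] The core of a cube contains the cores of its children, since $s_i\leq s_{i-1}$.
\item[(G3)] The depth varies by at most one on a cell.
\end{enumerate}

For a cube $B$ of level $m$, let $H_B$ be the sum of the terms whose cells lie in $B$. We expand every $h_x$ as a real linear combination of tensor products of one-site Hermitian matrices of norm at most one. The number of summands and the sum of the absolute values of the coefficients are at most $C$. By (G3), $H_B$ is layered with respect to any cube $A\subset B$, with exterior $B\setminus A$, and we may take
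\begin{equation}\label{JA}
J=J_A:=e^{-\kappa}+C\,\#\{x:\ h_x\neq0\text{ and its cell meets the collar of }A\}.
\end{equation}
This remains true if the spaces of the core and of the exterior are replaced by subspaces, because Galerkin restriction does not increase the norms of the $L_{j\mu}$ and $R_{j\mu}$.

\begin{algorithm}
Let $H$ and $m$ be given.
\begin{enumerate}
\item Draw $z$ uniformly from $\{0,\dots,r_m-1\}^D$. Set $S_A:=\mathbb{C}$ for the cubes of level $0$ and for those that do not meet $\Omega$.
\item For $i=1,\dots,m$ and each cube $A$ of level $i$ that meets $\Omega$, set
\[
\HH_0:=\HH_X\otimes\bigotimes_{A'\text{ child of }A}S_{A'},
\]
where $X$ is the core of $A$ without the cores of its children. Draw $g$ uniformly from the unit sphere of $\HH_0$. Compute $\varrho$ from (\ref{rho}) with $s=s_i$, $\vartheta=\vartheta_i$, $J=J_A$, and an admissible subspace $S_A\subset\HH_0$.
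\item For each cube $B$ of level $m$ that meets $\Omega$, with collar space $\CC$, compute a normalized ground state $\Psi_B$ of $H_B|_{S_B\otimes\CC}$.
\item Return $\Psi:=\bigotimes_B\Psi_B$ and $\langle\Psi,H\Psi\rangle$.
\end{enumerate}
\end{algorithm}

Each $S_A$ is stored as an isometry $U_A:S_A\to\HH_0$, so that $\Psi$ is a tree tensor network. The restriction of a product operator $O=\bigotimes_xO_x$ is computed by the recursion
\begin{equation}\label{recursion}
O|_{S_A}=U_A^*\Bigl(\bigotimes_{x\in X\cap\Omega}O_x\otimes\bigotimes_{A'}O|_{S_{A'}}\Bigr)U_A ,
\end{equation}
where on each space only the factors of $O$ at its own sites are taken. By linearity, this yields all the matrices needed in Steps 2--4.

\section{Complexity and Convergence Analysis}

\subsection{Estimates of the Propagator}

We use two standard facts on singular values $\sigma_i$. If $K_0,\dots,K_s$ have Hilbert--Schmidt norm at most one, then Horn's inequality \cite[Chapter II]{GK} and H\"older's inequality give
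\begin{equation}\label{Horn}
\sum_i\sigma_i(K_0\cdots K_s)^{2/(s+1)}\leq\sum_i\prod_{j=0}^s\sigma_i(K_j)^{2/(s+1)}\leq1 .
\end{equation}
Moreover, positive semi-definite matrices satisfy \cite{McC}
\begin{equation}\label{McC}
\tr(Y+Y')^q\leq\tr Y^q+\tr (Y')^q,\qquad0<q\leq1 .
\end{equation}

We also need the Poisson form of the Dyson series, cf.\ \cite{AN}. Let $Z$ and $O_\mu$ be matrices and $c_\mu\geq0$. Let $\omega$ be a Poisson process on $[0,t]$ in which points with mark $\mu$ occur at rate $c_\mu$. Denote its points by $t_1<\dots<t_l$ and their marks by $\mu_1,\dots,\mu_l$. Then
\begin{equation}\label{Dyson}
e^{-t(Z-\sum_\mu c_\mu O_\mu)}=e^{t\sum_\mu c_\mu}\,\EE\bigl[e^{-(t-t_l)Z}O_{\mu_l}\cdots e^{-(t_2-t_1)Z}O_{\mu_1}e^{-t_1Z}\bigr].
\end{equation}
Indeed, the configurations with $l$ points contribute exactly the $l$th term of the Dyson series.

\begin{lemma}\label{LemProp}
Let $H$ be layered, let (\ref{params}) hold, and let $t\geq0$ and $q:=1/(s+1)$. For every unit vector $\xi\in\CC\otimes\HH_{s+1}$ and every orthogonal projection $Q$ on $\HH_0$,
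\begin{equation}\label{leak}
\|Qe^{-tH}(g\otimes\xi)\|^2\leq e^{tJ}\,\tr\bigl(Q\varrho(t)\bigr).
\end{equation}
Furthermore,
\begin{equation}\label{decay}
\tr\varrho(t)^q\leq e^{2W+2qtJ}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_{s+1}$ be independent marked Poisson processes on $[0,t]$, where $\omega_j$ has the rates $c_{j\mu}$.

\textbf{Proof of (\ref{leak}).} We apply (\ref{Dyson}) with $Z=H_{\rm in}+H_{s+1}$. Every factor is a tensor product, so that
\[
e^{-tH}=e^{tJ_{s+1}}\,\EE\bigl[M(\omega_{s+1})\otimes M_{s+1}(\omega_{s+1})\bigr].
\]
Here $M$ is the time-ordered product formed from $H_{\rm in}$ and the $L_{s+1,\mu}$, and $M_{s+1}$ is that formed from $H_{s+1}$ and the $R_{s+1,\mu}$. Since $H_{s+1}\geq0$, we have $\|M_{s+1}\|\leq1$.

Applied to $\mathcal{L}$, formula (\ref{Dyson}) reads $e^{t\mathcal{L}}Y=e^{tJ_{s+1}}\EE[MYM^*]$. Define the random operator $G:\CC\to\HH_0\otimes\CC$ by $Gu:=M(g\otimes u)$. Then
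\begin{equation}\label{rhoG}
\varrho(t)=e^{tJ_{s+1}}\,\EE\bigl[\tr_{\CC}GG^*\bigr].
\end{equation}
By Jensen's inequality,
\begin{align*}
\|Qe^{-tH}(g\otimes\xi)\|^2&\leq e^{2tJ_{s+1}}\,\EE\|(QG\otimes M_{s+1})\xi\|^2\\
&\leq e^{2tJ_{s+1}}\,\EE\|QG\|_{\rm HS}^2=e^{tJ_{s+1}}\tr\bigl(Q\varrho(t)\bigr).
\end{align*}

\textbf{Proof of (\ref{decay}).} Let $J':=J_1+\dots+J_s$. We apply (\ref{Dyson}) with $Z=H_0+\dots+H_s$ to each exponential in $M(\omega_{s+1})$. Since Poisson processes on disjoint intervals are independent,
\[
M(\omega_{s+1})=e^{tJ'}\,\EE_{\omega_1,\dots,\omega_s}\bigl[M_0(\omega_1)\otimes M_1(\omega_1,\omega_2)\otimes\dots\otimes M_s(\omega_s,\omega_{s+1})\bigr].
\]
Here $M_i$ is the time-ordered product on $\HH_i$ formed from $H_i$, with $R_{i\mu}$ inserted at the points of $\omega_i$ (if $i\geq1$) and $L_{i+1,\mu}$ at those of $\omega_{i+1}$. Again $\|M_i\|\leq1$.

Let $a=\bigotimes_ia_i$ and $b=\bigotimes_ib_i$ run through an orthonormal product basis of $\CC$. Set $v_{ab}:=(I\otimes a^*)M(g\otimes b)\in\HH_0$, and define $G_{ab}:L^2(\omega_{s+1})\to\HH_0$ by $G_{ab}f:=\EE[fv_{ab}]$. Then $G_{ab}G_{ab}^*=\EE[v_{ab}v_{ab}^*]$, and (\ref{rhoG}) becomes
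\[
\varrho(t)=e^{tJ_{s+1}}\sum_{a,b}G_{ab}G_{ab}^* .
\]
By Fubini's theorem, $G_{ab}=e^{tJ'}K_0K_1\cdots K_s$ with
\begin{align*}
K_0f&:=\EE_{\omega_1}\bigl[f(\omega_1)M_0(\omega_1)g\bigr],\\
(K_if)(\omega_i)&:=\EE_{\omega_{i+1}}\bigl[\langle a_i,M_i(\omega_i,\omega_{i+1})b_i\rangle f(\omega_{i+1})\bigr],\qquad1\leq i\leq s.
\end{align*}
These are integral operators on probability spaces whose kernels are bounded by one. Hence their Hilbert--Schmidt norms are at most one, and (\ref{Horn}) yields $\tr(G_{ab}G_{ab}^*)^q\leq e^{2qtJ'}$. There are at most $e^{2W}$ pairs $(a,b)$, so (\ref{McC}) implies (\ref{decay}).
\end{proof}

\subsection{Error of a Single Truncation}

We now introduce the stabilized Chebyshev polynomial
\begin{equation}\label{filter}
F(x):=\frac{T_p(\delta x)}{T_p(\delta)}=\sum_{l=0}^pf_lx^l,\qquad\delta:=\cosh\vartheta .
\end{equation}
Up to an affine change of variable, this is the polynomial $1-\frac12P_{p,\nu}$ of \cite{GMS} with $\delta=1+\nu/p^2$. The damping $\nu$ is small there, whereas here it is of order $\kappa^2$. The properties we need are proved in Appendix \ref{AppA}.

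\begin{theorem}\label{ThmTrunc}
Let $H$ be layered and let (\ref{params}) and (\ref{CFL}) hold. Let $g$ be uniformly distributed on the unit sphere of $\HH_0$ and let $S$ be admissible for $g$. Then
\begin{equation}\label{dimS}
\log\dim S\leq2W+\frac{51\kappa}{\vartheta s}+\log\frac{14\kappa}{\vartheta}
\end{equation}
for every $g$, and
\begin{equation}\label{energy}
\EE\bigl[E_0(H|_{S\otimes\CC\otimes\HH_{s+1}})\bigr]\leq E_0(H)+2J\vartheta^2+2e^{-\kappa}.
\end{equation}
\end{theorem}

\begin{proof}
\textbf{(i) Dimension.} Since $J\Delta t=1$, estimates (\ref{decay}) and (\ref{McC}) give $\tr\varrho^q\leq(p+1)e^{2W+2qp}$. Hence
\[
\dim S\leq(\lambda_*/4)^{-q}\tr\varrho^q\leq2(p+1)\,e^{2W+q(7p+9\kappa)} .
\]
As $p\leq6\kappa/\vartheta$ and $\vartheta\leq1$, this implies (\ref{dimS}).

\textbf{(ii) Starting vector.} Fix a normalized ground state $\psi$ of $H$, independently of $g$. Its reduced state on $\HH_0$ has a unit eigenvector $v$ with eigenvalue at least $e^{-\kappa}$. Thus $\gamma:=\|(g^*\otimes I)\psi\|$ satisfies $\gamma^2\geq e^{-\kappa}|\langle g,v\rangle|^2$. For $0<y<1$,
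\[
\Pr\bigl[|\langle g,v\rangle|^2<y\bigr]=1-(1-y)^{\dim\HH_0-1}\leq e^\kappa y .
\]
Taking $y=e^{-3\kappa}$, we find that $\gamma\geq e^{-2\kappa}$ outside an event of probability at most $e^{-2\kappa}$. By (\ref{params}), that event contributes at most $e^{-\kappa}$ to the expected increase of the energy. From now on let $\gamma\geq e^{-2\kappa}$, and set $\xi:=\gamma^{-1}(g^*\otimes I)\psi$. Then $\|\xi\|=1$ and $\langle\psi,g\otimes\xi\rangle=\gamma$.

\textbf{(iii) Damping.} Let $H':=H-E_0(H)\geq0$ and
\[
\Phi:=F\bigl(e^{-\Delta tH'}\bigr)(g\otimes\xi),\qquad\eta:=J\vartheta^2/2 .
\]
Since $F(1)=1$, we have $\|\Phi\|\geq\langle\psi,\Phi\rangle=\gamma\geq e^{-2\kappa}$. If $\lambda\geq\eta$ is an eigenvalue of $H'$, then $e^{-\Delta t\lambda}\leq e^{-\vartheta^2/2}$, and Lemma \ref{LemCheb} gives $|F(e^{-\Delta t\lambda})|\leq2e^{-5\kappa}\leq e^{-4\kappa}$. Splitting the spectrum of $H'$ at $\eta$, we obtain
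\begin{equation}\label{lowenergy}
\|(H')^{1/2}\Phi\|\leq\eta^{1/2}\|\Phi\|+e^{\kappa/2}e^{-4\kappa}.
\end{equation}

\textbf{(iv) Projection.} Let $Q$ project onto $S^\perp$. By admissibility,
\[
\tr\bigl(Q\varrho(l\Delta t)\bigr)\leq\tr(Q\varrho)\leq e^\kappa\lambda_*,\qquad0\leq l\leq p .
\]
Testing $H$ with a product of ground states of the $H_i$ shows that $E_0(H)\leq J$. Therefore (\ref{leak}) and Lemma \ref{LemCheb} yield
\begin{equation}\label{QPhi}
\begin{aligned}
\|Q\Phi\|&\leq\sum_{l=0}^p|f_l|\,e^{l\Delta tE_0(H)}\,\|Qe^{-l\Delta tH}(g\otimes\xi)\|\\
&\leq e^p\,e^p\,e^{p/2}(e^\kappa\lambda_*)^{1/2}=e^{-4\kappa}.
\end{aligned}
\end{equation}
The vector $\Phi':=\Phi-Q\Phi$ lies in $S\otimes\CC\otimes\HH_{s+1}$. From (\ref{lowenergy}), (\ref{QPhi}) and $\|\Phi\|\geq e^{-2\kappa}$, we get
\[
\|(H')^{1/2}\Phi'\|\leq\bigl(\eta^{1/2}+2e^{-3\kappa/2}\bigr)\|\Phi\|,\qquad\|\Phi'\|^2\geq(1-e^{-4\kappa})\|\Phi\|^2\geq\tfrac12\|\Phi\|^2 .
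\]
Thus the Rayleigh quotient of $H'$ at $\Phi'$ is at most $4\eta+16e^{-3\kappa}\leq2J\vartheta^2+e^{-\kappa}$. Together with (ii), this proves (\ref{energy}).
\end{proof}

\begin{remark}
Both features taken from \cite{GMS} are needed. Without damping, $|F|$ returns to one at $p-1$ points of $(-1,1)$, and step (iii) fails. Moreover, the energy error is of order $\vartheta^2/\Delta t$. A time-step dictated by the whole operator would therefore give $\|H\|\vartheta^2$ in place of $J\vartheta^2$, which cannot be summed over the cubes.
\end{remark}

\subsection{Global Error Estimate}

\begin{lemma}\label{LemGlobal}
In the algorithm, $\dim S_A\leq e^{4W}$ for every cube $A$, and
\begin{equation}\label{total}
\EE\langle\Psi,H\Psi\rangle-E_0(H)\leq Cn\Bigl(\frac1{r_m}+\sum_{i=1}^m\frac1{r_is_i}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $z$ and a cube $B$ of level $m$, and treat the cubes inside $B$ one at a time, in the order of the algorithm. At any moment, let $V\subset\HH_B$ be the tensor product of the spaces $S_A$ of the maximal cubes treated so far and of the full spaces of all sites outside their cores. Initially $V=\HH_B$, and at the end $V$ is the space of Step 3.

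Let $A$, of level $i$, be the next cube. By (G2), every core treated so far lies in the core of $A$ or outside $A$. Hence $V=\HH_0\otimes\CC\otimes\HH_{s+1}$, where $\HH_0$ is the space of Step 2, $\CC$ is the full space of the collar, and $\HH_{s+1}\subset\HH_{B\setminus A}$. Thus $H_B|_V$ is layered with $J=J_A$.

We verify (\ref{params}) and the bound on $\dim S_A$ by induction. By (G1), $\dim\CC\leq e^W$. The set $X$ lies in the collars of the children, so
\[
\log\dim\HH_0\leq2^D(W+4W)=\kappa .
\]
Since $r_m\leq r_0^2$, the operator $H_B$ has at most $k^2$ terms. The spectrum of $H_B|_V$ therefore has width at most $2k^2\leq e^\kappa$, and Theorem \ref{ThmTrunc} applies. By (\ref{scales}) and (\ref{kW}),
\[
\frac{51\kappa}{\vartheta_is_i}=\frac{255}{256}W,\qquad\frac{14\kappa}{\vartheta_i}=\frac{70}{256}Ws_i\leq W^2\leq e^W .
\]
Hence (\ref{dimS}) gives $\dim S_A\leq e^{4W}$.

The vector $g$ is independent of all earlier draws. Conditionally on them, the truncation raises $E_0(H_B|_V)$ by at most $2J_A\vartheta_i^2+2e^{-\kappa}$ in expectation. We sum over all cubes that meet $\Omega$, of which there are at most $n$ on each level. Replacing $\sum_BH_B$ by $H$ changes both the energy of $\Psi$ and the smallest eigenvalue by at most $\|H-\sum_BH_B\|$. Thus the left-hand side of (\ref{total}) is at most
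\[
2\,\EE\Bigl\|H-\sum_BH_B\Bigr\|+2\sum_{i=1}^m\vartheta_i^2\,\EE\sum_{A\text{ of level }i}J_A+2mne^{-\kappa}.
\]
A given cell meets more than one cube of level $m$ with probability at most $D/r_m$. A given point lies in a collar of level $i$ with probability at most $2Ds_i/r_i$. By (\ref{JA}), the expected sum of the $J_A$ on level $i$ is therefore at most $Cns_i/r_i+ne^{-\kappa}$. Since $\vartheta_i=\Gamma/s_i\leq1$ and $me^{-\kappa}\leq C/r_m$, the assertion follows.
\end{proof}

\begin{theorem}\label{ThmMain}
Let $H$ be any Hamiltonian of the form (\ref{Ham}), let $0<\eps\leq1/2$, and let $k_D$ be given by (\ref{kD}). For a suitable $m=m(D,d,\eps)$, the algorithm uses at most
\[
n\,2^{Ck_D(\eps)}
\]
operations and returns a unit vector $\Psi$, together with its energy, that satisfies (\ref{goal}) with probability at least $2/3$.
\end{theorem}

\begin{proof}
By (\ref{scales}), $r_is_i=2^{(2-D)i}r_0^2/2$. Hence the right-hand side of (\ref{total}) is at most $n\,e_m$, where
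\[
\begin{array}{lll}
D=1:\quad & e_m=C\,4^{-m},\quad & k\leq C\,2^m,\\[2pt]
D=2: & e_m=C\,m4^{-m},\quad & k\leq C\,4^m,\\[2pt]
D\geq3: & e_m=C\,2^{-Dm}, & k\leq C\,2^{D(D-1)m}.
\end{array}
\]
Let $m\geq1$ be minimal with $e_m\leq\eps/3$. Then $k\leq Ck_D(\eps)$ in all three cases. The error $\langle\Psi,H\Psi\rangle-E_0(H)$ is non-negative, so Markov's inequality gives the stated probability.

At most $mn$ cubes are treated. By Lemma \ref{LemGlobal}, all matrices that occur, including $\mathcal{L}$, have dimension at most $e^{2(\kappa+W)}\leq2^{Ck}$. For each cube, the recursion (\ref{recursion}) and the evaluation of (\ref{rho}) take a number of matrix operations polynomial in $k$. The same holds for Steps 3 and 4.
\end{proof}

The best of $l$ independent runs fails with probability at most $3^{-l}$.

\begin{remark}\label{RemRound}
Definition \ref{DefAdm} leaves room for rounding errors. If $\tilde\varrho$ is Hermitian and $\|\tilde\varrho-\varrho\|\leq\lambda_*/4$, then by Weyl's inequality its eigenvectors with eigenvalues above $\lambda_*/2$ span an admissible subspace. Thus a backward stable diagonalization suffices, and no separation of eigenvalues is needed. Moreover, $\Delta t\leq e^\kappa$, $p\leq Ck^2$, and $\|e^{t\mathcal{L}}\|\leq e^{2p}$ for $0\leq t\leq p\Delta t$. Hence a number of bits polynomial in $k$ suffices for each matrix entry.
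\end{remark}

\section{Lower Bounds}

We now show that the exponents in Theorem \ref{ThmMain} are optimal, following the strategy of \cite{Marx}. An instance of the problem $\mathrm{Gap}(b,\gamma)$ is a graph with $N$ vertices and degree at most $b$. Each vertex is to be assigned one of $b$ letters, and each edge carries a constraint on the letters at its ends. It is promised that either all constraints can be satisfied or every assignment violates at least $\gamma N$ of them. The task is to decide which. By padding, we may take $b$ and $N$ to be powers of two. From now on, $c$ and $C$ are positive constants depending on $D$, $b$ and $\gamma$.

The randomized exponential time hypothesis (ETH) \cite{IPZ} states that no bounded-error algorithm solves 3-SAT in time subexponential in the number of variables. Gap-ETH \cite{Din16,MR} asserts the same for distinguishing satisfiable formulas with linearly many clauses from those in which a fixed fraction of the clauses must fail. By the degree reduction of \cite{PY}, Gap-ETH implies that $\mathrm{Gap}(b,\gamma)$ has no algorithm of time $2^{o(N)}$ for some $b$ and $\gamma$. By sparsification \cite{IPZ} and the PCP theorem of quasi-linear size \cite{Din07}, ETH implies that for some $b$ and $\gamma$ it has none of time $2^{O(N^{\alpha})}$ with $\alpha<1$.

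\subsection{Two and More Dimensions}

Here classical spins suffice, and the construction is a standard routing argument.

\begin{lemma}\label{LemHigh}
Let $D\geq2$. An instance of $\mathrm{Gap}(b,\gamma)$ can be mapped in polynomial time to a Hamiltonian (\ref{Ham}) with $d\leq C$ and $n\leq CN^{D/(D-1)}$ such that $E_0(H)=0$ if the instance is satisfiable and $E_0(H)\geq cN$ otherwise.
\end{lemma}

\begin{proof}
Let $r:=\lceil N^{1/(D-1)}\rceil$ and $\Omega:=\{1,\dots,r\}^{D-1}\times\{0,\dots,r\}$. Place the vertices at distinct points of the face of height $0$. Split the edges into at most $2b$ matchings and extend each to a permutation of that face.

By K\"onig's edge colouring theorem, a permutation of a finite set $X\times Y$ is a product of three permutations that change only the first, the second and the first component, respectively. By induction, a permutation of the face is a product of $2D-3$ permutations, each of which changes only one fixed coordinate. We route such a factor as follows. A point at which this coordinate equals $a$ ascends to height $a$, moves along the axis, and descends to its image. Each site is visited at most three times. By concatenation, every edge $uv$ obtains a lattice walk from $u$ to $v$, and each site is visited at most $C$ times in total.

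Give every vertex, and every visit of a walk to a site, a register that holds one letter. For each edge $uv$, penalize unequal letters in the register of $u$ and the first register of the walk, and in consecutive registers of the walk. Also penalize a violation of the constraint by the last register of the walk and that of $v$. After division by a constant, the sum of the penalties is a diagonal Hamiltonian of the form (\ref{Ham}). A satisfying assignment has energy zero. Conversely, each constraint violated by the vertex registers triggers one of its own penalties.
\end{proof}

\subsection{One Dimension}

On a line there is no room for the walks. Instead, we let the variables diffuse past each other. A \emph{token} is a pair $(v,a)$ of a vertex $v\in\{1,\dots,N\}$ and a letter $a$. Two tokens \emph{conflict} if they have the same vertex, or if their vertices are adjacent and their letters violate the constraint. For $1\leq e\leq N-1$, let $\mathcal{F}_e$ be the set of conflicting ordered pairs whose first vertex $v$ satisfies $\min\{v,N-1\}=e$. Then $|\mathcal{F}_e|\leq C$.

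Let $y=(y_1,\dots,y_N)$ range over all sequences of tokens, and let $\pi_e$ exchange the positions $e$ and $e+1$. For functions $\phi$ of $y$, we define
\[
\mathcal{Q}(\phi):=\sum_y\sum_{e=1}^{N-1}\Bigl(|\phi(y)-\phi(\pi_ey)|^2+\mathbf{1}\bigl[(y_e,y_{e+1})\in\mathcal{F}_e\bigr]\,|\phi(y)|^2\Bigr).
\]

\begin{lemma}\label{LemTokens}
If every assignment violates at least $\gamma N$ constraints, then
\[
\mathcal{Q}(\phi)\geq\frac{c}{N\log N}\|\phi\|^2\qquad\text{for all }\phi .
\]
\end{lemma}

\begin{proof}
The form $\mathcal{Q}$ decouples according to the multiset of tokens, so we fix that multiset. We make equal tokens distinguishable, which multiplies $\mathcal{Q}(\phi)$ and $\|\phi\|^2$ by the same factor.

We claim that there are at least $\gamma N/(4b)$ disjoint conflicting pairs. Suppose that $N_0$ vertices occur in no token. As there are $N$ tokens, there are at least $N_0/2$ disjoint pairs with equal vertices. This proves the claim if $N_0\geq\gamma N/(2b)$. Otherwise, choose one token for every vertex that occurs. The chosen tokens violate at least $\gamma N-bN_0\geq\gamma N/2$ constraints, and the corresponding edges contain a matching of size at least $\gamma N/(4b)$.

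Fix one of these pairs, $(t,t')\in\mathcal{F}_{e_0}$. For $x\neq x'$, let $w(x,x')$ be the norm of the restriction of $\phi$ to the sequences with $y_x=t$ and $y_{x'}=t'$. Then $\sum w^2=\|\phi\|^2$. Set
\[
\mathcal{E}(w):=w(e_0,e_0+1)^2+\sum_{x\neq x'}\sum_e|w(x,x')-w(\pi_ex,\pi_ex')|^2 .
\]
By the triangle inequality, $\mathcal{E}(w)$ is at most the sum of those terms $(y,e)$ of $\mathcal{Q}(\phi)$ in which $t$ or $t'$ is at position $e$ or $e+1$. Since the pairs are disjoint, the sum of $\mathcal{E}(w)$ over all of them is at most $2\mathcal{Q}(\phi)$.

Extend $w$ to the diagonal by $w(x,x):=w(x,x+1)$ for $x<N$ and $w(N,N):=w(N,N-1)$. The grid neighbours of a diagonal point are joined to each other by a bounded number of exchanges. Hence the Dirichlet form of $w$ on the $N\times N$ grid is at most $C\mathcal{E}(w)$. The effective resistance between any two points of that grid is $O(\log N)$ \cite{CRRST}. Comparing with the point $(e_0,e_0+1)$, we get $w^2\leq C\log N\,\mathcal{E}(w)$ everywhere, and so $\|\phi\|^2\leq CN^2\log N\,\mathcal{E}(w)$. Summation over the pairs concludes the proof.
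\end{proof}

A token takes $O(\log N)$ bits. In Appendix \ref{AppB}, we realize $\mathcal{Q}$ with bounded local dimension and obtain the following.

\begin{lemma}\label{LemLine}
Let $D=1$. An instance of $\mathrm{Gap}(b,\gamma)$ can be mapped in polynomial time to a Hamiltonian (\ref{Ham}) with $d\leq C$ and $n\leq CN\log N$ such that $E_0(H)=0$ if the instance is satisfiable and $E_0(H)\geq c/(N\log^{13}N)$ otherwise.
\end{lemma}

\begin{theorem}\label{ThmLower}
For every $D\geq1$ there is a $d$ with the following property. Suppose that a bounded-error algorithm approximates $E_0(H)$ within $\eps n$ for all Hamiltonians (\ref{Ham}) in time $n^{O(1)}2^{k(\eps)}$. If
\[
k(\eps)=o\bigl(\eps^{-1/2}\log^{-7}(1/\eps)\bigr)\quad(D=1),\qquad k(\eps)=o\bigl(\eps^{-(D-1)}\bigr)\quad(D\geq2),
\]
then Gap-ETH fails. If $k(\eps)=O(\eps^{-\alpha})$ for some $\alpha<\max\{1/2,D-1\}$, then ETH fails.
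\end{theorem}

\begin{proof}
In Lemma \ref{LemLine}, the accuracy $\eps=cN^{-2}\log^{-14}N$ separates the two cases. In Lemma \ref{LemHigh}, $\eps=cN^{-1/(D-1)}$ does so. The algorithm thus solves $\mathrm{Gap}(b,\gamma)$ in time $2^{o(N)}$ under the first assumption, and in time $2^{O(N^{\alpha'})}$ with $\alpha'<1$ under the second.
\end{proof}

\section{Concluding Remarks}

The algorithm of Section \ref{SecHier} approximates the ground state energy per site of an arbitrary quantum lattice Hamiltonian. Its analysis rests on a damped Chebyshev polynomial and on a time-step that is restricted only by the couplings across a collar. By Theorems \ref{ThmMain} and \ref{ThmLower}, the optimal power of $1/\eps$ in the logarithm of the cost is $\max\{1/2,D-1\}$ under ETH.

In particular, the ground state energy of any chain of $n$ spins can be computed up to a constant additive error in time $2^{O(\sqrt n)}$, and up to an error $n/\log^2n$ in polynomial time. For translation-invariant interactions, we may apply Theorem \ref{ThmMain} to one cube of side $O(1/\eps)$. This yields the energy density of the infinite lattice in time $2^{O(k_D(\eps))}$.

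The bounds on the logarithm of the cost still differ by a factor $\log(1/\eps)$ for $D=2$ and by a factor $\log^7(1/\eps)$ for $D=1$. The algorithm is randomized, and its constants have not been optimized for practical use. It returns a state of low energy, which need not be close to a ground state.

\appendix

\section{Estimates for the Stabilized Polynomial}\label{AppA}

\begin{lemma}\label{LemCheb}
The polynomial $F$ in (\ref{filter}) satisfies $F(1)=1$,
\[
|F(x)|\leq2e^{-p\vartheta}\quad\text{for }0\leq x\leq e^{-\vartheta^2/2},\qquad\text{and}\qquad\sum_{l=0}^p|f_l|\leq e^p .
\]
\end{lemma}

\begin{proof}
We have $\delta=\cosh\vartheta\leq e^{\vartheta^2/2}$. In the stated range, therefore, $0\leq\delta x\leq1$ and $|T_p(\delta x)|\leq1$, while $T_p(\delta)=\cosh(p\vartheta)\geq e^{p\vartheta}/2$.

Let $a_p$ be the sum of the absolute values of the coefficients of $T_p$. The three-term recurrence gives $a_{p+1}\leq2a_p+a_{p-1}$, with $a_0=a_1=1$. Hence $a_p\leq(1+\sqrt2)^p\leq e^p$. Since $\delta\geq1$ and $T_p(\delta)=\cosh(p\vartheta)\geq\delta^p$, we conclude that $\sum_l|f_l|\leq a_p$.
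\end{proof}

\section{Reduction to Bounded Local Dimension}\label{AppB}

We prove Lemma \ref{LemLine} by means of sweeping clocks in the manner of \cite{AGIK}, with one clock for each exchange $\pi_e$.

\subsection*{Configurations}
Encode tokens by $\ell:=\log_2(bN)$ bits. Take a chain of $N$ blocks of $\ell$ sites each. Every site holds one data bit and one symbol on each of two tracks. Tokens are written from left to right in odd blocks and from right to left in even blocks. Reversing the data of two adjacent blocks then exchanges their tokens.

Clock $e$, $1\leq e\leq N-1$, uses the track $e\bmod2$ on the blocks $e$ and $e+1$, whose sites we number $1,\dots,2\ell$. Its valid words are
\[
\tc^{2\ell},\qquad\ta^{i-1}\,h\,\tb^{j-i}\,\tc^{2\ell-j},\qquad\Sigma_1\cdots\Sigma_j\,\tc^{2\ell-j}\qquad(1\leq i\leq j\leq2\ell).
\]
The first word is called idle. In the second, the head $h$ is one of $\hl_0,\hr_0,\hl_1,\hr_1$. In the third, $\Sigma_i$ is the set of those elements of $\mathcal{F}_e$ whose encoding agrees with the data at the sites $1,\dots,i$. Since $|\mathcal{F}_e|\leq C$, a bounded number of symbols suffices.

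A configuration is \emph{legal} if all clock words are valid, unused track positions hold $\tc$, and every site holds $\tc$ on at least one track. These conditions involve at most two adjacent sites each. Indeed, a word is valid if and only if it does not start with $\tb$ or end with $\ta$, its adjacent pairs have the form $\ta\ta$, $\ta h$, $h\tb$, $h\tc$, $\tb\tb$, $\tb\tc$, $\tc\tc$, $\Sigma\Sigma'$ or $\Sigma\tc$, and each $\Sigma_i$ is obtained correctly from $\Sigma_{i-1}$ and the $i$th data bit, where $\Sigma_0:=\mathcal{F}_e$.

\subsection*{Moves}
For each clock and $\theta\in\{0,1\}$, we allow the following reversible moves:
\begin{enumerate}
\item $\tc\tc\leftrightarrow\hl_\theta\tc$ and $\tc\tc\leftrightarrow\Sigma_1\tc$ at the sites $1,2$;
\item $\hl_\theta\leftrightarrow\hr_\theta$ at the site $1$;
\item $\hr_\theta\tb\leftrightarrow\ta\hr_\theta$;
\item $\hr_\theta\tc\tc\leftrightarrow\ta\hl_\theta\tc$ and $\Sigma_j\tc\tc\leftrightarrow\Sigma_j\Sigma_{j+1}\tc$, where the last $\tc$ is omitted if it would lie beyond the site $2\ell$;
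\item $\ta\hl_\theta\leftrightarrow\hl_\theta\tb$, where the two data bits are exchanged if $\theta=1$;
\item $\hr_1\leftrightarrow\hr_0$ at the site $2\ell$.
\end{enumerate}
In (1) and (4), the other track must hold $\tc$ at the site where a $\tc$ is removed or created. A clock changes data only at sites where its own symbol is not $\tc$. Hence all moves preserve legality.

For fixed $\theta$, the moves (1)--(5) arrange the words with a head of index $\theta$ in a single path that starts at the idle word. For $j=1,\dots,2\ell$, the head appears at the site $j$, walks to the site $1$, turns, and returns to $j$. If $\theta=1$, it carries the $j$th bit to the front, so that the first $j$ bits are then reversed. At the end of the path the two tokens are exchanged. The words of the third kind form another path from the idle word.

Thus legal configurations correspond bijectively to pairs $(u,y)$. Here $u$ lists the positions of all clocks on their paths, subject to the condition that no two clocks occupy the same site. The sequence $y$ is arbitrary, and is read off after running all clocks back to idle without move (6). Moves (1)--(5) leave $y$ unchanged, while move (6) of clock $e$ replaces $y$ by $\pi_ey$. Each clock has $P=O(\ell^2)$ positions.

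\subsection*{The Hamiltonian}
Let $\hat H$ be the sum of the following positive semi-definite terms:
\begin{itemize}
\item $(\zeta-\zeta')(\zeta-\zeta')^*$ for every move between local basis vectors $\zeta$ and $\zeta'$;
\item a unit penalty for every violated legality condition;
\item for every $e$, a unit penalty if clock $e$ holds a nonempty set at its site $2\ell$.
\end{itemize}
Each term acts on at most three consecutive sites, and each site meets a bounded number of terms. After grouping the sites in pairs and dividing by a constant, $\hat H$ has the form (\ref{Ham}). The span of the legal configurations is invariant, and $\hat H\geq1$ on its orthogonal complement.

Suppose that the instance is satisfiable. The $N$ tokens of a satisfying assignment have no conflicts. Hence the sum of all legal configurations with this multiset of tokens has energy zero.

Now suppose that it is not, and let $\psi(u,y)$ be supported on legal configurations. Fix $e$. Group the configurations into classes by fixing the positions of all clocks other than $e-1,e,e+1$ and the set $\{y,\pi_ey\}$. A class has at most $2P^3$ elements. It is connected by moves of these three clocks, since they can all be run back to idle, after which clock $e$ moves freely. If $(y_e,y_{e+1})\in\mathcal{F}_e$, the class also contains a configuration that incurs the last penalty of clock $e$.

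Let $\mathcal{E}$ be the part of $\langle\psi,\hat H\psi\rangle$ due to the moves within the class and to that penalty on the class. The Cauchy--Schwarz inequality along a simple path gives, for each element $(u,y)$ of the class,
\[
|\psi(u,y)-\psi(u,\pi_ey)|^2\leq2P^3\mathcal{E},\qquad\mathbf{1}\bigl[(y_e,y_{e+1})\in\mathcal{F}_e\bigr]\,|\psi(u,y)|^2\leq2P^3\mathcal{E}.
\]
We sum over the elements, the classes and $e$. Every move is counted at most three times, so that
\[
\sum_u\mathcal{Q}\bigl(\psi(u,\cdot)\bigr)\leq24P^6\,\langle\psi,\hat H\psi\rangle .
\]
Since $P^6\leq C\log^{12}N$, Lemma \ref{LemTokens} yields $E_0(\hat H)\geq c/(N\log^{13}N)$. This proves Lemma \ref{LemLine}. \qed

\end{document}
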